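\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\Nor}{\operatorname{Nor}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Jac}{\operatorname{Jac}}

\begin{document}

\title[Meeks' convex curve conjecture]
{On the convexity of the level sets of minimal surfaces: a proof of Meeks' convex curve conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{Sh}, Shiffman proved that a minimal annulus bounded by two convex curves in parallel planes has convex level sets. Meeks conjectured in 1978 that the hypothesis on the topology is unnecessary. In this paper, we prove the conjecture: every compact connected minimal surface bounded by two convex curves in parallel planes of $\R^3$ is an embedded annulus, and its intermediate level sets are strictly convex. No symmetry, stability, genus bound or smoothness of the curves is assumed. The topological conclusion also holds for nonparallel planes, provided that neither curve meets the plane of the other. The proof averages the Morse inequalities for a family of two-point functions on the product of the two sides of the surface.
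\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the convexity of the level sets of the height function on a minimal surface with convex boundary curves, when the height function is not known in advance to be free of critical points.

Whether level sets inherit the convexity of the boundary is a classical question for elliptic and parabolic equations. In convex rings it was answered by Gabriel \cite{Ga} and Lewis \cite{Le} for harmonic and $p$-harmonic functions, and by Borell \cite{Bo} for the heat equation with zero initial data. Korevaar \cite{Ko} approached it through a constant rank theorem and a deformation. That method was extended to fully nonlinear elliptic equations by Bian-Guan-Ma-Xu \cite{BGMX}, to immersed hypersurfaces of prescribed mean curvature by Hu-Ma-Ou \cite{HMO}, and to spacetime level sets by Chen-Ma-Salani \cite{CMS} and Chen \cite{Ch}. The last paper, which is our starting point, includes equations of mean curvature type.

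These constant rank theorems assume that the level sets are weakly convex and that $|\nabla u|>0$. For a solution in a convex ring, the second assumption can usually be checked by the maximum principle. A minimal surface spanning two curves, however, may be unstable and need not be a graph. There the second assumption is the main difficulty.

In 1956, Shiffman \cite{Sh} obtained one of the first results of the whole theory: if a minimal \emph{annulus} is bounded by convex curves in two horizontal planes, then all its horizontal sections are convex. On an immersed orientable minimal surface of genus $g$ with the same boundary, the height function has $2g$ critical points, counted with multiplicity. So Shiffman's topological hypothesis is exactly the condition $|\nabla u|>0$ for the height function. In 1978, Meeks \cite{Me} conjectured that it always holds, that is, that two convex curves in parallel planes bound no compact connected minimal surface of positive genus. This is known as the convex curve conjecture; see \cite{MP}.

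Several special cases are known. Schoen \cite{Sc} used Alexandrov reflection to treat curves with two common vertical planes of symmetry. Meeks-White \cite{MW1,MW2} treated stable surfaces and described all the minimal annuli, also for extremal pairs of curves in nonparallel planes. Ros \cite{Ro} treated the case where one curve is a vertical translate of the other. Ekholm-White-Wienholtz \cite{EWW} showed that a counterexample would be embedded, and Traizet \cite{Tr} obtained results for planes close to each other. A recent account of the problem is given by Tkachev \cite{Tk}.

We use the classical notion of a solution of the Plateau problem.

\begin{definition}\label{def1}
A \emph{convex curve} is the boundary of a compact convex set with nonempty interior in a plane of $\R^3$. Let $\Gamma_0,\Gamma_1$ be disjoint convex curves. A \emph{compact connected minimal surface bounded by $\Gamma_0\cup\Gamma_1$} is a continuous map $\Phi:\Sigma\to\R^3$, where $\Sigma$ is a smooth compact connected Riemannian surface with boundary, such that $\Phi$ is harmonic and weakly conformal in the interior and maps $\partial\Sigma$ homeomorphically onto $\Gamma_0\cup\Gamma_1$. Branch points and self-intersections are allowed, and $\Sigma$ need not be orientable.
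\end{definition}

Our main result is the following.

\begin{theorem}\label{th1}
Let $\Gamma_0,\Gamma_1$ be convex curves in two distinct parallel planes of $\R^3$. Then every compact connected minimal surface bounded by $\Gamma_0\cup\Gamma_1$ is an embedded annulus. It meets each plane strictly between the two given planes transversally, in a convex curve of positive curvature.
\end{theorem}

The new assertion is the topological one, and it does not need the planes to be parallel.

\begin{theorem}\label{th2}
Let $\Gamma_0,\Gamma_1\subset\R^3$ be convex curves, neither of which meets the plane of the other. Then every compact connected minimal surface bounded by $\Gamma_0\cup\Gamma_1$ is an embedded annulus, and its Gauss map is injective in the interior.
\end{theorem}

Meeks-White \cite{MW1} proved that two smooth convex curves in distinct parallel planes bound at most two minimal annuli, and that if there are two, then one is stable and the other is unstable. With Theorem \ref{th1}, this counts all connected solutions of the Plateau problem.

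\begin{corollary}
Two smooth convex curves in distinct parallel planes bound at most two compact connected minimal surfaces. If there are two, then one is a stable annulus and the other is an unstable annulus.
\end{corollary}

We describe the proof for smooth strictly convex curves. A surface of genus $g$ divides a convex body into two regions $V$ and $W$, with first Betti numbers $g+1$ and $g$. So the second Betti number of $V\times W$ is at least $g(g+1)$. For a unit vector $\xi$ and a small $\e>0$, we apply Morse theory on $V\times W$ to the two-point function
\begin{equation}\label{1.1}
G(x,y)=\frac{\e+\xi\cdot(x-y)}{|x-y|^2}
\end{equation}
where it is positive, and to its numerator elsewhere. This produces at least $g(g+1)$ critical points of index two. Each of them is a pair of saddle points with a common normal $N$. Convexity of the curves allows at most $g+1$ saddle points with a given normal, and hence at most $g(g+1)/2$ pairs. Minimality implies that at a critical point of index two the map $N\mapsto\xi$ does not increase area, up to an error $O(\e)$. After averaging over $\xi$, each of the two functions therefore has at most $g(g+1)/2$ critical points of index two. The upper and lower bounds agree, and equality forces the Gauss map to be injective.

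\begin{remark}
Several ingredients come from earlier work. Lemma \ref{lem:collar} and the last step in the proof of Theorem \ref{th1} follow Shiffman \cite{Sh}, and Lemma \ref{lem:emb} is the argument of \cite{EWW}. We include their proofs to cover nonsmooth curves. Averaging Morse inequalities over directions is the method of Chern-Lashof \cite{CL}, and the way we bound a determinant by a trace is familiar from the Alexandrov-Bakelman-Pucci estimate. Adding minimal surfaces at points with the same normal was studied by Rosenberg-Toubiana \cite{RT}. Two-point functions have long been used for level sets, together with the maximum principle; see \cite{Ga,CW}. The quantity $2(x-y)\cdot N/|x-y|^2$, which is the limit of our $\kappa$ below, is the one used by Andrews \cite{An} and Brendle \cite{Br}. The new step is Theorem \ref{th3}, which counts saddle points of a two-point function instead of examining its maximum.
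\end{remark}

\begin{remark}
The proof is specific to surfaces in $\R^3$. We make no claim about minimal hypersurfaces of higher dimension.
\end{remark}

Section 2 collects the preliminary facts. Section 3 proves the two-point inequality, Theorem \ref{th3}. Theorems \ref{th2} and \ref{th1} are deduced from it in Section 4.

\section{Preliminaries}

Throughout, $\Phi:\Sigma\to\R^3$ is as in Theorem \ref{th2}. We put $M=\Phi(\Sigma)$ and $M^\circ=\Phi(\Sigma\setminus\partial\Sigma)$. For $i=0,1$, let $\ell_i$ be the affine function with $|\nabla\ell_i|=1$ which vanishes on $\Gamma_i$ and is positive on $\Gamma_{1-i}$, and let $n_i=-\nabla\ell_i$.

Since $M$ is not contained in a plane, the strong maximum principle and analyticity show that a nonconstant affine function, composed with $\Phi$, has no interior local extremum. In particular $\ell_0,\ell_1>0$ on $M^\circ$.

We write $\sigma$ for the area measure on $\Sp$, normalized to have total mass one. Homology has real coefficients, and $b_k=\dim H_k$.

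\subsection{Level sets near the boundary}

The harmonic function $t=\ell_i\circ\Phi$ vanishes exactly on one component of $\partial\Sigma$. It is smooth up to that component, and its gradient does not vanish there by the Hopf lemma. Let $s$ be a conjugate harmonic function. For small $\delta_0>0$, the pair $(s,t)$ identifies the collar $\{\ell_i\circ\Phi\le\delta_0\}$ conformally with $(\R/a\mathbb Z)\times[0,\delta_0]$ for some $a>0$, and the two collars are disjoint. We will decrease $\delta_0$ finitely many times.

In suitable Euclidean coordinates, $\Phi=(f,t)$ on the collar, where $f$ is complex valued and harmonic. With $z=s+\sqrt{-1}\,t$, conformality reads $f_z\overline{f_{\bar z}}=1/4$. Hence
\begin{equation}\label{2.1}
f_s=f_z\Big(1+\frac1{4|f_z|^2}\Big),\qquad |f_s|\ge1\qquad\text{for } t>0.
\end{equation}
So $\Phi$ is an immersion there, transversal to the planes $\{\ell_i=\delta\}$. The level curve $\Gamma_i^\delta=\Phi(\{t=\delta\})$ is a closed, regular, real analytic plane curve. Its tangent angle $\omega=\arg f_s=\arg f_z$ is a harmonic function on the strip $\R\times(0,\delta_0]$, because $f_z$ is holomorphic and has no zeros.

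\begin{lemma}\label{lem:collar}
Choose the sign of $s$ so that $f(\cdot,0)$ runs counterclockwise. Then
\begin{equation}\label{2.2}
\omega(s+a,t)=\omega(s,t)+2\pi,\qquad \omega_s(s,t)\ge-Ct .
\end{equation}
Consequently the total absolute curvature of $\Gamma_i^\delta$ is at most $2\pi+C\delta$. The constants $C$ are independent of $s,t,\delta$.
\end{lemma}

\begin{proof}
Let $\theta(s)$ be the angle of the forward tangent of $\Gamma_i$ at $f(s,0)$. By convexity we may take $\theta$ nondecreasing, with $\theta(s+a)=\theta(s)+2\pi$, and each interval $J(s)=[\theta(s-),\theta(s+)]$ has length less than $\pi$. Let $\mathcal H$ denote the Poisson integral in the upper half-plane.

Fix $s_0$, and let $e$ be a unit vector whose inner product with every direction in $J(s_0)$ is positive. Then $e\cdot f(\cdot,0)$ agrees near $s_0$ with a bounded, continuous, nondecreasing function $\psi$ on $\R$. We have $(\mathcal H\psi)_s\ge0$, and $e\cdot f-\mathcal H\psi$ extends harmonically across $t=0$ near $s_0$ by odd reflection. So $e\cdot f_s\ge-O(t)$ near $(s_0,0)$. Since $|f_s|\ge1$, every cluster value of $f_s/|f_s|$ at $(s_0,0)$ has nonnegative inner product with $e$. This holds for all such $e$, so the angle of the cluster value lies in $J(s_0)$ modulo $2\pi$.

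Small half-discs are connected. Hence there is one integer $k(s_0)$ such that $\omega$ takes values in an arbitrarily small neighborhood of $J(s_0)+2\pi k(s_0)$ on a sufficiently small half-disc about $(s_0,0)$. For $s$ near $s_0$, the interval $J(s)$ lies in a small neighborhood of $J(s_0)$. So $k$ is locally constant, and we may assume $k\equiv0$.

It follows that the constant $\omega(s+a,t)-\omega(s,t)\in2\pi\mathbb Z$ equals $2\pi$. Moreover, $\omega-2\pi s/a$ is bounded and tends to $\theta-2\pi s/a$ at each continuity point of $\theta$. Set
\[
\omega_0=2\pi s/a+\mathcal H(\theta-2\pi s/a).
\]
This function is nondecreasing in $s$, because $\theta$ is. The difference $\omega-\omega_0$ is bounded, periodic and harmonic, with boundary value zero outside a countable set. So it extends by odd reflection, and its $s$-derivative is $O(t)$. This proves \eqref{2.2}. Finally,
\[
\int_0^a|\omega_s(s,\delta)|\,ds=2\pi+2\int_0^a\max\{-\omega_s(s,\delta),0\}\,ds\le2\pi+2Ca\delta. \qedhere
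\]
\end{proof}

\subsection{Embeddedness and the two sides of the surface}

\begin{lemma}\label{lem:emb}
The map $\Phi$ is injective and has no interior branch points.
\end{lemma}

\begin{proof}
Let $p\in M^\circ$, and let $\Theta$ be the number of its preimages, where a branch point of order $m$ is counted $m+1$ times. Put $X=\Phi-p$ and $\Sigma_\delta=\{\ell_0\circ\Phi\ge\delta,\ \ell_1\circ\Phi\ge\delta\}$, with $\delta$ small. On a minimal surface $\Delta\log|X|=2|X^\perp|^2/|X|^4$, where $X^\perp$ is the normal part of $X$. If $\eta$ is the outer conormal, the divergence theorem gives
\[
2\pi\Theta+\int_{\Sigma_\delta}\frac{2|X^\perp|^2}{|X|^4}=\int_{\partial\Sigma_\delta}\frac{X\cdot\eta}{|X|^2}.
\]
The right side is at most the length of the two spherical curves $X/|X|$. By Rolle's theorem, on a closed curve a function $e\cdot X$ has at least as many critical points as zeros. By Crofton's formula, that length is therefore at most the total absolute curvature of $\Gamma_0^\delta\cup\Gamma_1^\delta$, which is at most $4\pi+C\delta$.

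The integral on the left increases as $\delta\downarrow0$, and its limit is positive. Indeed, if $X^\perp\equiv0$, then differentiation shows that $X$ lies in the kernel of the second fundamental form, and $M$ would be planar. Hence $\Theta<2$. Since $M^\circ$ is disjoint from $\Gamma_0\cup\Gamma_1$, the lemma follows.
\end{proof}

Fix a closed ball $\mathbb B$ whose interior contains $M$ and, if the two planes intersect, a point of their common line. For $0<\delta\le\delta_0$ put
\[
\Omega_\delta=\mathbb B\cap\{\ell_0\ge\delta,\ \ell_1\ge\delta\},\qquad M_\delta=M\cap\Omega_\delta .
\]
The surface $M_\delta$ is homeomorphic to $\Sigma$. It is properly embedded in the convex body $\Omega_\delta$, and meets the two flat faces transversally along $\Gamma_0^\delta$ and $\Gamma_1^\delta$. So it separates $\Omega_\delta$ into two components. In particular $\Sigma$ is orientable, and we denote its genus by $g$.

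The curves $\Gamma_i^\delta$ divide $\partial\Omega_\delta$ into two plane discs $D_i^\delta$ and an annulus. Each disc lies on the side of $M_\delta$ opposite to the annulus. Let $W_\delta$ be the closure of the component containing the discs, and $V_\delta$ the closure of the other one. Then $\chi(\partial W_\delta)=2-2g$ and $\chi(\partial V_\delta)=-2g$. The Euler characteristic of a compact $3$-manifold is half that of its boundary, so
\begin{equation}\label{2.3}
\chi(W_\delta)=1-g,\qquad b_1(W_\delta)\ge g,\qquad b_1(V_\delta)\ge g+1 .
\end{equation}
For $\delta'<\delta$ we have $W_\delta=W_{\delta'}\cap\Omega_\delta$, and hence $V_{\delta'}\cap W_\delta=M_\delta$.

Let $\nu:M^\circ\to\Sp$ be the unit normal pointing out of the regions $W_\delta$. It is a nonconstant weakly conformal map. So it is open, its critical points are isolated, and it is finite-to-one on each $M_\delta$.

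\subsection{Morse inequalities on domains with corners}

A \emph{domain with corners} is a compact set $P\subset\R^m$ which is given near each of its points by finitely many smooth inequalities with linearly independent gradients. The sets $V_\delta$, $W_\delta$ and their products are of this kind. The \emph{stratum} through $z\in P$ is the submanifold on which the same inequalities are active. The cone generated by the outer normals of the faces through $z$ is denoted by $\Nor_zP$. It is $\{0\}$ at an interior point.

Let $G:P\to(-\infty,+\infty]$ be continuous, and smooth where it is finite. We call $z$ \emph{critical} if $\nabla G(z)\in\Nor_zP$. A critical point is \emph{nondegenerate} if $\nabla G(z)$ lies in the relative interior of this cone and the restriction of $G$ to the stratum has nondegenerate Hessian at $z$. Since we work with superlevel sets, its \emph{index} is the number of \emph{positive} eigenvalues of this Hessian.

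We use the following standard result; see \cite[Chapters 3 and 5]{JJT}, where these critical points appear as Kuhn-Tucker points of $-G$, or \cite{GM}.

\begin{proposition}\label{prop:morse}
Let $c<c'$ be real numbers. Suppose that all critical points in $\{c\le G\le c'\}$ are nondegenerate and lie in $\{c<G<c'\}$. Then they are finite in number. Up to homotopy, $\{G\ge c\}$ is obtained from $\{G\ge c'\}$ by attaching one $k$-cell for each of them of index $k$. In particular, if $m_k$ of them have index $k$, then
\[
b_k(\{G\ge c\},\{G\ge c'\})\le m_k,\qquad \chi(\{G\ge c\},\{G\ge c'\})=\sum_k(-1)^km_k .
\]
\end{proposition}

\subsection{Points with a given normal}

Let $Z_\delta\subset\Sp$ be the union of the following sets: the points $\pm n_0,\pm n_1$; the images of the critical points of $\nu$ in $M_\delta$; the curves $\nu(\Gamma_i^\delta)$; and the great circles orthogonal to the tangent of $\Gamma_i^\delta$ at the finitely many zeros of its curvature. Thus $Z_\delta$ is a finite union of points and closed real analytic curves.

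For $N\notin Z_\delta$ define the finite sets
\begin{align*}
I_\delta(N)&=\{p\in M_\delta\setminus\partial M_\delta:\ \nu(p)=N\},\\
E_\delta(N)&=\bigcup_{i=0,1}\{p\in\Gamma_i^\delta:\ N=\alpha_p\nu(p)+\beta_pn_i\text{ for some }\alpha_p>0,\ \beta_p\in\R\}.
\end{align*}
A point $p$ of either set is a critical point of the function $q\mapsto-N\cdot q$ on its stratum, which is the surface or the curve respectively. Let $L_p$ be the Hessian of this function at $p$. Since $N\notin Z_\delta$, it is invertible, and $\beta_p\ne0$ on $E_\delta(N)$. Define a symmetric endomorphism of $N^\perp$ by
\[
R_p=L_p^{-1}\pi_p,
\]
where $\pi_p$ is the orthogonal projection onto the tangent space of the stratum. By the implicit function theorem, $p$ is locally a smooth function of $N$, and
\begin{equation}\label{2.4}
dp=R_p\,dN .
\end{equation}
If $p\in I_\delta(N)$, then $L_p=d\nu_p$. By minimality it has signature $(1,1)$, and $\tr R_p=0$. If $p\in E_\delta(N)$, then $L_p$ is a nonzero number and $\tr R_p=1/L_p$.

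The saddle points of $V_\delta$ and of $W_\delta$ for the direction $N$ form the sets
\begin{align*}
A_\delta(N)&=I_\delta(N)\cup\{p\in E_\delta(N):\ \beta_p<0,\ L_p>0\},\\
B_\delta(N)&=I_\delta(N)\cup\{p\in E_\delta(N):\ \beta_p>0,\ L_p<0\}.
\end{align*}
By definition,
\begin{equation}\label{2.5}
\tr R_p\ge0\quad\text{on }A_\delta(N),\qquad \tr R_p\le0\quad\text{on }B_\delta(N).
\end{equation}

\begin{lemma}\label{lem:count}
Let $e_\delta(N)=\#E_\delta(N)-2$. For each $\delta$, the function $e_\delta$ is nonnegative and bounded, and $\int_{\Sp}e_\delta\,d\sigma\le C\delta$ with $C$ independent of $\delta$. Moreover,
\begin{equation}\label{2.6}
\#A_\delta\le g+1+e_\delta,\qquad \#B_\delta\le g+1+e_\delta,\qquad \#(B_\delta\setminus I_\delta)\le e_\delta .
\end{equation}
\end{lemma}

\begin{proof}
A point $p\in\Gamma_i^\delta$ belongs to $E_\delta(N)$ exactly when the outer normal of the plane domain $D_i^\delta$ at $p$ is the normalized projection of $N$ onto its plane. The number of such points is bounded in $N$, since the curvature of $\Gamma_i^\delta$ has finitely many zeros. Its mean is $1/2\pi$ times the total absolute curvature of $\Gamma_i^\delta$, so Lemma \ref{lem:collar} gives the integral bound. A maximum point of $q\mapsto N\cdot q$ on $\Gamma_i^\delta$ belongs to $E_\delta(N)$ and has $L_p>0$. This gives $e_\delta\ge0$ and the third inequality in \eqref{2.6}.

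Now apply Proposition \ref{prop:morse} to $q\mapsto N\cdot q$ on all of $W_\delta$. The critical points of index one form the set $B_\delta(N)$. The other critical points are the points of $E_\delta(N)$ with $\beta_p>0$ and $L_p>0$, and they have index zero. By \eqref{2.3},
\[
\#I_\delta\le\#B_\delta=g-1+\#\{p\in E_\delta:\ \beta_p>0,\ L_p>0\}.
\]
Hence both $\#A_\delta$ and $\#B_\delta$ are at most $g-1+\#E_\delta$.
\end{proof}

\subsection{Two auxiliary lemmas}

These lemmas will be used for the case of equality.

\begin{lemma}\label{lem:trans}
No nonempty open subset of $M^\circ$ is mapped into $M^\circ$ by a nonzero translation.
\end{lemma}

\begin{proof}
Suppose that the translation by $v\ne0$ does so. Let $\Omega^\circ=\{\ell_0>0,\ \ell_1>0\}$, and consider the nonempty sets
\[
M^-=\{p\in M^\circ:\ p+v\in\Omega^\circ\},\qquad M^+=\{p\in M^\circ:\ p-v\in\Omega^\circ\}.
\]
The surface $M^\circ$ is a closed real analytic submanifold of $\Omega^\circ$. By analytic continuation, $M^-+v\subset M^\circ$ if $M^-$ is connected, and $M^+-v\subset M^\circ$ if $M^+$ is connected.

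Put $a_i=\nabla\ell_i\cdot v$. If $a_0,a_1\ge0$, then $M^-=M^\circ$ and $M^\circ+v\subset M^\circ$, which is impossible for a bounded set. The case $a_0,a_1\le0$ is symmetric. After replacing $v$ by $-v$ if necessary, we may assume $a_0>0>a_1$.

Then $M^-=M^\circ\cap\{\ell_1>|a_1|\}$. Every component of $M\cap\{\ell_1>|a_1|\}$ contains a local maximum point of $\ell_1$ on $M$, and this point must lie on $\Gamma_0$. The set $\Gamma_0\cap\{\ell_1>|a_1|\}$ is connected by convexity. So $M\cap\{\ell_1>|a_1|\}$ is a connected surface with boundary, and its interior $M^-$ is connected and dense in it. The same reasoning applies to $M^+=M^\circ\cap\{\ell_0>a_0\}$.

The affine function $\varphi=\ell_0/a_0+\ell_1/|a_1|$ is invariant under the translation by $v$, and $\varphi>1$ on $M^-$. Passing to the limit in the two inclusions above, we obtain
\[
(\Gamma_0\cap\{\varphi>1\})+v\subset M^\circ,\qquad (\Gamma_1\cap\{\varphi>1\})-v\subset M^\circ .
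\]
Hence the maximum of $\varphi$ on $M$ is attained in $M^\circ$. This is a contradiction unless $\varphi$ is constant on $\R^3$. In that case $\varphi>1$ everywhere, and the same contradiction is obtained from any nonzero linear function which vanishes at $v$.
\end{proof}

\begin{lemma}\label{lem:strict}
Suppose that $\nu$ is not injective on $M^\circ$. Then there are a closed disc $U\subset\Sp$ and smooth local inverses $x,y:U\to M^\circ$ of $\nu$ such that
\[
(x(N)-y(N))\cdot N>0,\qquad \det(R_{x(N)}-R_{y(N)})\ne0\qquad\text{for all }N\in U.
\]
\end{lemma}

\begin{proof}
Since $\nu$ is open and has isolated critical points, it has two local inverses $x,y$ with disjoint images on some disc. Put $X=x-y$. By Lemma \ref{lem:trans}, $X$ is not constant. So $dX=R_x-R_y$ is nonzero on a smaller disc. It is symmetric and trace free, so its determinant is nonzero there.

The function $h=X\cdot N$ satisfies $dh=X\cdot dN$. If it vanished on a disc, then $X$ would vanish there too. So after shrinking the disc again, and exchanging $x$ and $y$ if necessary, we have $h>0$.
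\end{proof}

\section{A two-point inequality for the two sides of the surface}

In this section we fix $0<\delta'<\delta\le\delta_0$ and write
\[
V=V_{\delta'},\qquad W=W_\delta,\qquad P=V\times W,\qquad Z=Z_{\delta'}\cup Z_\delta .
\]
Two different levels are used so that the errors $e_{\delta'}$ and $e_\delta$ can later be removed one after the other. For points $x,y$ and a unit vector $N$ we use the notation
\[
X=x-y,\qquad h=X\cdot N,\qquad R=R_x-R_y .
\]
Here $R_x$ always refers to the strata of $M_{\delta'}$, and $R_y$ to those of $M_\delta$. For $N\notin Z$ let
\[
\mathcal P(N)=\{(x,y)\in A_{\delta'}(N)\times B_\delta(N):\ h>0\}.
\]
For $(x,y)\in\mathcal P(N)$ define
\[
w(x,y)=\min\Big\{1,\ \frac{h^2|\det R|}{|X|^4}\Big\}\quad\text{if }x\in I_{\delta'}(N)\text{ and }y\in I_\delta(N),
\]
and $w(x,y)=0$ otherwise.

\begin{theorem}\label{th3}
With this notation,
\begin{equation}\label{3.1}
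b_1(V)\,b_1(W)\le\int_{\Sp}\sum_{(x,y)\in\mathcal P(N)}\big(2-w(x,y)\big)\,d\sigma(N).
\end{equation}
\end{theorem}

The proof occupies the remainder of the section.

\subsection{Contact triples}

We call $(x,y,N)\in V\times W\times\Sp$ a \emph{contact triple} if
\[
-N\in\Nor_xV,\qquad N\in\Nor_yW,\qquad h>0 .
\]

\begin{lemma}\label{lem:triple}
Every contact triple has the following properties.
\begin{enumerate}
\item Either $x\in M_{\delta'}\setminus\partial M_{\delta'}$ and $N=\nu(x)$, or $x\in\Gamma_i^{\delta'}$ for some $i$ and $N=\alpha\nu(x)+\beta n_i$ with $\alpha>0\ge\beta$.
\item Either $y\in M_\delta\setminus\partial M_\delta$ and $N=\nu(y)$, or $y\in\Gamma_i^\delta$ for some $i$ and $N=\alpha\nu(y)+\beta n_i$ with $\alpha>0$, $\beta\ge0$.
\item $h\le C_1|X|^2$, where $C_1$ depends only on $M$, $\delta$ and $\delta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $-N$ were an outer normal of the convex body $\Omega_{\delta'}$ at $x$, then $h\le0$, because $y\in\Omega_{\delta'}$. At a point of $\Gamma_i^{\delta'}$, the cone $\Nor_xV$ is generated by $-\nu(x)$ and $n_i$. These two facts give (1).

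For (2) we only have to exclude the case $y\in D_i^\delta$, $N=n_i$. In that case $h=\delta-\ell_i(x)>0$, so $x$ lies in the collar of $\Gamma_i$. There $\nu(x)$ is not parallel to $n_i$, which contradicts (1).

If $N=\nu(x)$, then (3) holds because $M_{\delta'}$ is a smooth compact embedded surface containing $x$ and $y$. If $x\in\Gamma_i^{\delta'}$, then $|X|\ge\delta-\delta'$, and so $h\le|X|^2/(\delta-\delta')$.
\end{proof}

Let $T$ be the set of contact triples with $N\notin Z$. By Lemma \ref{lem:triple} and \eqref{2.4}, it is a smooth surface on which $N$ is a local coordinate, and
\begin{equation}\label{3.2}
dX=R\,dN\qquad\text{on }T.
\end{equation}
The number of points of $T$ over a given $N$ is bounded, by Lemma \ref{lem:count}.

\begin{lemma}\label{lem:null}
The contact triples with $N\in Z$ lie in a countable union of points and smooth curves.
\end{lemma}

\begin{proof}
The set $Z$ is covered by finitely many real analytic maps $\gamma:\mathbb S^1\to\Sp$, some of them constant. Fix one of these, a stratum $S$ of $M_{\delta'}$ and a stratum $S'$ of $M_\delta$. Consider the real analytic set of all $(x,y,u)\in S\times S'\times\mathbb S^1$ such that $\gamma(u)$ is normal to $S$ at $x$ and to $S'$ at $y$. If one of the strata is $\Gamma_i^{\delta'}$ or $\Gamma_i^\delta$, restrict to the open set where $\gamma(u)\ne\pm n_i$. By Lemma \ref{lem:triple}, no contact triple is lost.

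The projection to the variable $u$ now has finite fibers. A real analytic set is a countable union of analytic submanifolds \cite{BM}, and here each of them must have dimension at most one.
\end{proof}

\subsection{The two-point functions and their critical points}

Fix $0<\e<1/(8C_1)$. For $\xi\in\Sp$ define on $P$
\[
\Lambda=\e+\xi\cdot X,\qquad G=\frac{\Lambda}{|X|^2},
\]
with $G=+\infty$ where $X=0$. We will use $\Lambda$ on $\{\Lambda\le0\}$ and $G$ on $\{\Lambda\ge0\}$. For a function $F$ of $X$ with $\nabla F\ne0$, the point $(x,y)$ is critical exactly when the vector $N=-\nabla F/|\nabla F|$ satisfies $-N\in\Nor_xV$ and $N\in\Nor_yW$.

At a critical point of $\Lambda$ with $\Lambda\le0$ we have $N=-\xi$ and $h\ge\e$. So $(x,y,N)$ is a contact triple.

At a point where $0\le G<\infty$, put $\lambda=2G$. Then
\[
\nabla_XG=\frac{\xi-\lambda X}{|X|^2},\qquad \xi\cdot X=\frac\lambda2|X|^2-\e .
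\]
Let $\rho=|\lambda X-\xi|$. Expanding $\rho^2$ and $(\lambda X-\xi)\cdot X$, we find
\begin{equation}\label{3.3}
\rho^2=1+2\lambda\e,\qquad \rho h=\e+\frac\lambda2|X|^2,
\end{equation}
where $N$ is determined by
\begin{equation}\label{3.4}
\xi=\lambda X-\rho N .
\end{equation}
In particular $\rho\ge1$ and $h>0$. So every critical point of $G$ with $G\ge0$ also gives a contact triple. On $\{\Lambda=0\}$ the two functions have the same critical points, and these satisfy $N=-\xi$ and $h=\e$.

Suppose that \eqref{3.3} holds for a contact triple, with $\lambda\ge0$ and $\rho\ge1$. Lemma \ref{lem:triple}(3) gives $\lambda\le2C_1\rho$ and $\e\le\rho C_1|X|^2$. Then $\rho^2\le1+4C_1\e\rho$, and therefore
\begin{equation}\label{3.5}
1\le\rho\le1+4C_1\e,\qquad \lambda\le3C_1,\qquad |X|>2\e .
\end{equation}
We put $\kappa=\lambda/\rho$. For $\lambda>0$, this is the curvature of the level sphere of $G$ in the variable $X$.

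\begin{lemma}\label{lem:index}
Let $(x,y,N)\in T$.
\begin{enumerate}
\item If this triple comes from a critical point of $\Lambda$, then the critical point is nondegenerate. If its index is two, then $(x,y)\in\mathcal P(N)$.
\item If it comes from a critical point of $G$ with $G>0$, then the critical point is nondegenerate exactly when $\det(I-\kappa R)\ne0$. If it is nondegenerate of index two, then $(x,y)\in\mathcal P(N)$ and
\begin{equation}\label{3.6}
0<\det(I-\kappa R)\le1-w(x,y)\mathbf 1_{\{h\ge2\e\}} .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N\notin Z$, in both cases the gradient lies in the relative interior of the normal cone. Let $n_+$ denote the number of positive eigenvalues.

The Hessian of $\Lambda$ on the stratum is $L=L_x\oplus(-L_y)$, which is invertible. Each of the two summands has at most one positive eigenvalue. So $n_+(L)\le2$. By Lemma \ref{lem:triple}, equality holds exactly when $x\in A_{\delta'}(N)$ and $y\in B_\delta(N)$. This proves (1).

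For (2), let $u,v\in N^\perp$ be tangent to the strata at $x$ and $y$. Differentiating $G|X|^2=\Lambda$ twice in the direction $u-v$, which is orthogonal to $\nabla_XG$, gives
\[
D_X^2G(u-v,u-v)=-\lambda|u-v|^2/|X|^2 .
\]
Since $\nabla_XG=-\rho N/|X|^2$, the Hessian of $G$ on the stratum is $\rho/|X|^2$ times
\[
Q(u,v)=L_x(u,u)-L_y(v,v)-\kappa|u-v|^2 .
\]
Let $K(u,v)=u-v\in N^\perp$. Then $Q=L-\kappa K^*K$ and $KL^{-1}K^*=R$. The two Schur complements of the symmetric matrix
\[
\begin{pmatrix}L&K^*\\ K&\kappa^{-1}I\end{pmatrix}
\]
are $Q$ and $\kappa^{-1}I-R$. By Sylvester's law of inertia, $Q$ and $I-\kappa R$ have the same nullity, and
\begin{equation}\label{3.7}
n_+(Q)+2=n_+(L)+n_+(I-\kappa R).
\end{equation}
Both terms on the right are at most two. So $n_+(Q)=2$ forces $(x,y)\in\mathcal P(N)$, and it forces $I-\kappa R$ to be positive definite. By \eqref{2.5} we have $\tr R\ge0$. The inequality of arithmetic and geometric means now gives
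\[
0<\sqrt{\det(I-\kappa R)}\le1-\frac\kappa2\tr R\le1 .
\]
If $x\in I_{\delta'}(N)$ and $y\in I_\delta(N)$, then $R$ is trace free, so $\det(I-\kappa R)=1-\kappa^2|\det R|$. If also $h\ge2\e$, then \eqref{3.3} gives $\kappa=2(h-\e/\rho)/|X|^2\ge h/|X|^2$. This proves \eqref{3.6}.
\end{proof}

\subsection{The Jacobian of the map $N\mapsto\xi$}

The parameter $\xi$ can be recovered from the contact triple. Eliminating $\lambda$ from \eqref{3.3} gives
\[
|X|^2\rho^2-4\e h\rho-(|X|^2-4\e^2)=0 .
\]
For $|X|>2\e$ this equation has exactly one positive root $\rho$, which is a smooth function of $(X,N)$. Define
\[
\lambda=\frac{\rho^2-1}{2\e},\qquad \Xi(X,N)=\lambda X-\rho N .
\]
Then \eqref{3.3} holds, and it implies $|\Xi|=1$. By \eqref{3.4} and \eqref{3.5}, at every critical point of $G$ with $G\ge0$ the map $\Xi$ is defined and $\Xi(X,N)=\xi$. Let $T_\e$ be the open subset of $T$ on which $|X|>2\e$ and $\lambda>0$.

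\begin{lemma}\label{lem:jac}
The absolute Jacobian of $\Xi:T_\e\to\Sp$ with respect to the coordinate $N$ is
\begin{equation}\label{3.8}
\Jac\Xi=\frac{\rho^2}{\rho-2\e h/|X|^2}\,|\det(I-\kappa R)| .
\end{equation}
The first factor is positive and at most $\mu_\e:=(1+4C_1\e)^2/(1-2C_1\e)$.
\end{lemma}

\begin{proof}
By \eqref{3.3} we have $d\rho=(\e/\rho)\,d\lambda$. Together with \eqref{3.2}, this gives
\[
d\Xi=-\rho(I-\kappa R)\,dN+Y\,d\lambda,\qquad Y=X-\frac\e\rho N .
\]
Apply $d\Xi$ to an orthonormal basis of $N^\perp$, and take the determinant of the two resulting vectors together with $Y$. The terms containing $d\lambda$ drop out. Since $d\Xi$ takes values in $\Xi^\perp$, and $I-\kappa R$ takes values in $N^\perp$, we get
\[
|\Xi\cdot Y|\,\Jac\Xi=\rho^2\,|N\cdot Y|\,|\det(I-\kappa R)| .
\]
By \eqref{3.3},
\begin{align*}
N\cdot Y&=h-\frac\e\rho=\frac\kappa2|X|^2,\\
\Xi\cdot Y&=\frac\lambda2|X|^2-\e-\frac\e\rho(\lambda h-\rho)=\frac\kappa2\big(\rho|X|^2-2\e h\big).
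\end{align*}
By \eqref{3.5} and Lemma \ref{lem:triple}(3), we have $\rho-2\e h/|X|^2\ge1-2C_1\e>0$. Both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}

The surface $T$ has finite area in the coordinate $N$. So for all but countably many $\e$, its subset $\{h=\e\}$ has area zero. Fix such an $\e<1/(8C_1)$. Then almost every $\xi\in\Sp$ has the following three properties.
\begin{enumerate}
\item[(a)] $-\xi\notin Z$, and there is no contact triple with $N=-\xi$ and $h=\e$.
\item[(b)] $\xi\ne\Xi(X,N)$ for every contact triple with $N\in Z$ and $|X|>2\e$.
\item[(c)] $\xi$ is a regular value of $\Xi:T_\e\to\Sp$.
\end{enumerate}
Here (b) follows from Lemma \ref{lem:null}, and (c) from Sard's theorem.

Fix such a $\xi$. By (a), there is no critical point on $\{\Lambda=0\}$. By (a) and Lemma \ref{lem:index}(1), the critical points of $\Lambda$ in $\{\Lambda<0\}$ are nondegenerate, and the number $m^-(\xi)$ of those of index two satisfies
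\begin{equation}\label{3.9}
m^-(\xi)\le\#\mathcal P(-\xi).
\end{equation}
By (b), the critical points of $G$ in $\{0<G<\infty\}$ give distinct points of $T_\e\cap\Xi^{-1}(\xi)$. By (c), \eqref{3.8} and Lemma \ref{lem:index}(2), they are nondegenerate. Let $m^+(\xi)$ be the number of those of index two. The area formula, \eqref{3.6} and Lemma \ref{lem:jac} give
\begin{equation}\label{3.10}
\int_{\Sp}m^+(\xi)\,d\sigma(\xi)\le\mu_\e\int_{\Sp}\sum_{(x,y)\in\mathcal P(N)}\big(1-w(x,y)\mathbf 1_{\{h\ge2\e\}}\big)\,d\sigma(N).
\end{equation}

Next we bound $m^++m^-$ from below. Let $P_0=\{\Lambda\ge0\}=\{G\ge0\}$ and $P_c=\{G\ge c\}$. By \eqref{3.5}, no $c>2C_1$ is a critical value of $G$. For such $c$, Proposition \ref{prop:morse} gives
\[
b_2(P_0,P_c)\le m^+(\xi),\qquad b_2(P,P_0)\le m^-(\xi).
\]
On $P_c$ we have $c|X|^2\le\e+|X|$. So as $c\to\infty$, the compact sets $P_c$ shrink to the diagonal
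\[
\mathcal D=\{(p,p):\ p\in V\cap W\}\cong M_\delta .
\]
Both $\mathcal D$ and $P$ are neighborhood retracts in $\R^6$. For large $c$, join each point of $P_c$ by a segment to its image under a retraction onto $\mathcal D$, and retract the segment onto $P$. This is a homotopy in $P$ from the inclusion $P_c\subset P$ to a map into $\mathcal D$.

Since $M_\delta$ is a connected surface with nonempty boundary, $H_2(\mathcal D)=0$. Hence $H_2(P_c)\to H_2(P)$ is zero, and $H_2(P)\to H_2(P,P_c)$ is injective. By the K\"unneth formula and the exact sequence of the triple $(P,P_0,P_c)$,
\begin{equation}\label{3.11}
b_1(V)\,b_1(W)\le b_2(P)\le b_2(P,P_c)\le m^+(\xi)+m^-(\xi).
\end{equation}

Integrate \eqref{3.11} over $\xi$, and use \eqref{3.9} and \eqref{3.10}. Then let $\e\to0$ through the admissible values. Since $\mu_\e\to1$ and $\#\mathcal P$ is bounded, dominated convergence gives \eqref{3.1}. \qed

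\section{The topology of the surface and the convexity of its level sets}

\subsection{Proof of Theorem \ref{th2}}

By Lemma \ref{lem:emb}, the surface is embedded. Suppose that $\nu$ is not injective on $M^\circ$, and take $U$, $x(N)$, $y(N)$ from Lemma \ref{lem:strict}. The sets $x(U)$ and $y(U)$ are compact in $M^\circ$. So for all small $\delta$, all $\delta'<\delta$ and all $N\in U\setminus Z$, the pair $(x(N),y(N))$ belongs to $\mathcal P(N)$ and to $I_{\delta'}(N)\times I_\delta(N)$. The number
\[
w_0=\int_Uw(x(N),y(N))\,d\sigma(N)
\]
is positive and independent of $\delta$ and $\delta'$. Theorem \ref{th3} and \eqref{2.3} give
\begin{equation}\label{4.1}
g(g+1)+w_0\le2\int_{\Sp}\#\mathcal P(N)\,d\sigma(N).
\end{equation}
We now estimate $\#\mathcal P(N)$ for $N\notin Z$, using \eqref{2.6}.

\smallskip
\emph{Case 1: $e_{\delta'}(N)=0$.} Then $\#A_{\delta'}(N)\le g+1$. If $(x,y)\in\mathcal P(N)$ and $y\in I_\delta(N)$, then $x$ and $y$ are distinct points of $A_{\delta'}(N)$, since $I_\delta(N)\subset I_{\delta'}(N)$. The condition $(x-y)\cdot N>0$ holds for at most one ordering of two points. So there are at most $g(g+1)/2$ such pairs. There are at most $(g+1)e_\delta(N)$ pairs with $y\notin I_\delta(N)$. Thus
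\[
\#\mathcal P(N)\le\frac{g(g+1)}2+(g+1)e_\delta(N).
\]

\emph{Case 2: $e_{\delta'}(N)\ge1$.} Then
\[
\#\mathcal P(N)\le\#A_{\delta'}(N)\cdot\#B_\delta(N)\le(g+2)\,e_{\delta'}(N)\,\big(g+1+\sup e_\delta\big).
\]

Combining the two cases with the integral bound in Lemma \ref{lem:count}, we obtain
\begin{equation}\label{4.2}
\int_{\Sp}\#\mathcal P\,d\sigma\le\frac{g(g+1)}2+C(g+1)\delta+C(g+2)\big(g+1+\sup e_\delta\big)\delta' .
\end{equation}
Insert \eqref{4.2} in \eqref{4.1}. Let first $\delta'\to0$, and then $\delta\to0$. The result is $w_0\le0$, a contradiction.

So $\nu$ is injective on $M^\circ$. As it is also open, $M^\circ$ is homeomorphic to an open subset of $\Sp$. Hence $g=0$. Since $\Sigma$ has two boundary components, it is an annulus. \qed

\subsection{Proof of Theorem \ref{th1}}

Let the planes be $\{x_3=0\}$ and $\{x_3=d\}$. By Theorem \ref{th2}, the surface is an embedded annulus. What remains is Shiffman's theorem, which follows quickly from Lemma \ref{lem:collar}.

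Identify $\Sigma$ conformally with a cylinder $(\R/a\mathbb Z)\times[0,d]$, with $t=0$ corresponding to $\Gamma_0$. By the maximum principle $x_3\circ\Phi=t$. So $\Phi=(f,t)$, and \eqref{2.1} holds for $0<t<d$. The surface is therefore transversal to the intermediate planes, and $\omega_s$ is a harmonic function on the whole open cylinder.

Choose the sign of $s$ so that $\Gamma_0$ is traversed counterclockwise. The rotation index of $f(\cdot,t)$ is independent of $t\in(0,d)$. By Lemma \ref{lem:collar} it equals one, and then $\Gamma_1$ is traversed counterclockwise as well. The same lemma gives $\liminf\omega_s\ge0$ at both boundary circles. By the maximum principle $\omega_s\ge0$. Since $\int_0^a\omega_s\,ds=2\pi$, the strong maximum principle gives $\omega_s>0$.

Each intermediate level set is thus a simple closed plane curve with curvature $\omega_s/|f_s|>0$. \qed

\end{document}
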